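\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\lm}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\xx}{\mathsf x}
\newcommand{\mD}{\mathcal D}
\newcommand{\mG}{\mathcal G}
\newcommand{\mL}{\mathcal L}
\newcommand{\mR}{\mathcal R}
\newcommand{\mU}{\mathcal U}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ad}{{\rm ad}}

\title{\textbf{KAM for quasi-linear Hamiltonian PDEs\\ under a spectral gap condition}}
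\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent\textbf{Abstract.}
We prove an abstract KAM theorem for Hamiltonian perturbations that have the \emph{same order} as the unperturbed vector field. The frequencies grow like $j^p$, $p\ge3$, and the structural hypothesis concerns only the spectral gaps of the linearized operator with frozen coefficients. The tori are smooth and linearly stable. We deduce the existence of quasi-periodic solutions of quasi-linear KdV and fourth order Schr\"odinger equations on an interval, and the persistence of large finite gap solutions of KdV under quasi-linear perturbations of low regularity in $x$. The proof replaces pseudo-differential calculus by adiabatic perturbation theory, within a Nash-Moser scheme that needs high regularity only in the angles.
\end{small}

\section{Introduction and main results}

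Consider a Hamiltonian PDE whose linear frequencies grow like $j^p$, with a perturbation of order $\delta$. For $\delta<p-1$ (Kuksin \cite{K}, Kappeler-P\"oschel \cite{KP}) and for $\delta=p-1$ (Liu-Yuan \cite{LY}) the persistence of invariant tori follows from abstract theorems, whose hypotheses concern the spectrum. For \emph{quasi-linear} equations, where $\delta=p$, the known results are proved one equation at a time. The first ones are due to Baldi, Berti and Montalto \cite{Airy,KdV,mKdV}. In \cite{mKdV} these authors explain why they do not expect a single abstract theorem for quasi-linear PDEs: the transformations that reduce the linearized operator to constant coefficients depend strongly on the equation.

In this paper we prove such a theorem for all systems with $p\ge3$ whose frozen linearized operators have well separated eigenvalues. No differential structure is assumed, and the linearized operator is never conjugated to constant coefficients order by order.

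\smallskip

Let $E$ be a real Hilbert space, the energy space. Let $J$ be a compact, injective, skew-adjoint operator on $E$, and let $\Om(h,k):=\la Jh,k\ra$ be the symplectic form. Both $\la\,,\ra$ and $\Om$ are extended \emph{bilinearly} to complex vectors. Let $X\subset E$ be a continuously embedded Banach space such that $J:E\to X$ is bounded. We consider the system
\begin{equation}\label{eq}
J\dot u=\nabla H(\xi,\e,u),\qquad \xx:=(\xi,\e,u)\in\mR:=\Xi\times[-\e_*,\e_*]\times\mU ,
\end{equation}
where $\Xi\subset\R^\nu$ is a closed ball, $\mU\subset X$ is open and bounded, and $\nabla$ is the gradient for the scalar product of $E$. For KdV one takes for $E$ the functions in $H^1(\T)$ with zero average, $X=H^4\cap E$ and $\Om(h,k)=\int(\pa_x^{-1}h)k\,dx$.

\begin{description}
\item[(H1) Regularity.] $H$ is real on $\mR$ and holomorphic on a complex neighbourhood of $\mR$ of fixed radius. There $\nabla H$ is bounded and holomorphic with values in $X$, and the Hessian $S:=d_u\nabla H$ is bounded and holomorphic with values in $\mL(E)$. Moreover $\nabla H(\xi,0,u)=S^0(\xi)u$, where $S^0(\xi)$ is invertible on $E$ and on $X$.

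\item[(H2) Ellipticity.] For $\xi\in\Xi$, the nonzero spectrum of $(S^0)^{-1}J$ consists of algebraically simple eigenvalues $1/(\ii\lm_j^0)$, $j\in\Z\setminus\{0\}$, with $0<\lm^0_1<\lm^0_2<\dots$ and $\lm^0_{-j}=-\lm^0_j$. For some $j_0\ge0$, $S^0$ is coercive on the spectral complement of the modes $|j|\le j_0$.
\end{description}
The linearized equation with frozen coefficients is $J\dot h=Sh$. Its generator is $A:=T^{-1}$, where
\[
T:=S^{-1}J .
\]
By (H1), $S-S^0$ may be any small bounded quadratic form on the energy space. Thus the perturbation of $A$ may have the same order as $A$. For small $\e_*$ the eigenvalues of $A$ on $\mR$ are still imaginary (Lemma \ref{lem:scalar}). We denote them by $\ii\lm_j(\xx)$, ordered as above and counted with multiplicity.

\begin{description}
\item[(H3) Gap condition.] There are $p\ge3$, $c,C>0$ and a sequence $\eta_j\to0$ such that, on $\mR$, the gaps $g_j:=\lm_{j+1}-\lm_j$, $j\ge1$, satisfy
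\[
c\,j^{p-1}\le g_j\le Cj^{p-1},\qquad \|d_{(\xi,u)}g_j\|\le(C|\e|+\eta_j)\,j^{p-1}.
\]
\end{description}
Fix tangential sites $\bS^+=\{\bar\jmath_1,\dots,\bar\jmath_\nu\}$ and let $\bS^c:=\Z\setminus(\bS^+\cup-\bS^+\cup\{0\})$. Choose eigenvectors $\mathsf e_i(\xi)$ of the unperturbed generator for the eigenvalues $\ii\lm^0_{\bar\jmath_i}$, analytic in $\xi$, and let $\mathsf e_{-i}:=\bar{\mathsf e}_i$. For $\e=0$ the torus
\[
U^0(\ph):=\sum_{i=1}^\nu\big(e^{\ii\ph_i}\mathsf e_i+e^{-\ii\ph_i}\mathsf e_{-i}\big)
\]
is invariant, with frequency vector $\om^0(\xi):=(\lm^0_{\bar\jmath_1},\dots,\lm^0_{\bar\jmath_\nu})$. We assume that these tori lie in $\mU$, and we set $\lm_0^0=\lm_0:=0$.

\begin{description}
\item[(H4) Non-degeneracy.] The map $\om^0$ is a diffeomorphism of $\Xi$ onto its image. For $l\in\Z^\nu$ and $j\ne k$ in $\bS^c\cup\{0\}$, the function $\om^0\cdot l+\lm_j^0-\lm_k^0$ does not vanish identically.
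\end{description}

\begin{theorem}[KAM for perturbations of maximal order]\label{thm:main}
Assume {\rm(H1)--(H4)}. For every $\gamma>0$ there are $\e_0,C>0$ with the following property. For $|\e|<\e_0$ there is a compact set $\Xi_\e\subset\Xi$, with $|\Xi\setminus\Xi_\e|<\gamma$, such that for all $\xi\in\Xi_\e$ equation \eqref{eq} has a quasi-periodic solution $U(\om t)$, where $\om$ is diophantine, $U\in C^\infty(\T^\nu,X)$ and
\[
\|U-U^0\|_{C^1(\T^\nu,X)}+|\om-\om^0|\le C|\e| .
\]
This solution is linearly stable: every solution $h\in C(\R,E)$ of the linearized equation is, for some $v\in\R^\nu$, of the form
\begin{equation}\label{stab}
h(t)=h_b(t)+t\,v\cdot\pa_\ph U(\om t),\qquad \sup_t\|h_b(t)\|+|v|\le C\|h(0)\| .
\end{equation}
\end{theorem}

We give two applications. The first concerns the quasi-linear equations
\begin{align}
u_t&=\pa_x\frac{\delta H}{\delta u},& H&=\int_0^{2\pi}\Big(\frac12u_x^2+\frac12V(x)u^2+f(x,u,u_x)\Big)dx,\label{kdv}\\
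\ii u_t&=\frac{\delta H}{\delta u},& H&=\int_0^{1}\Big(\frac12|u_{xx}|^2+\frac12V(x)|u|^2+f(x,u,u_x,u_{xx})\Big)dx .\label{nls}
\end{align}
In \eqref{nls} we identify $\C$ with $\R^2$ and take the real gradient. The density $f$ is any real analytic function of $u$ and its derivatives near zero, with values in the $C^4$ functions of $x$, that vanishes to order three. We consider three problems:
\begin{description}
\item[(A)] equation \eqref{kdv} on the circle, with $\int u\,dx=0$;
\item[(B)] equation \eqref{kdv} on the interval, with $u(t,0)=u(t,2\pi)=0$ and $\int u\,dx=0$;
\item[(C)] equation \eqref{nls} with clamped ends, $u=u_x=0$ at $x=0,1$.
\end{description}
In (B) the constraint on the mass is the third boundary condition: the flux $\delta H/\delta u$ is the same at both ends.

\begin{theorem}[Boundary value problems]\label{thm:bvp}
For each of {\rm(A), (B), (C)} there is a residual subset $\mathcal V$ of a ball of $C^4$ centred at zero with the following property. Given $V_0\in\mathcal V$ and any set $\bS^+$ of $\nu$ sites, there are $W_1,\dots,W_\nu\in C^4$ such that, for every $f$ and almost every small $\xi\in\R^\nu$, the equation with potential $V=V_0+\sum\xi_iW_i$ has linearly stable quasi-periodic solutions
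\[
u(t)=\e\,U^0(\om t)+o(\e),\qquad\om=\om^0+o(1),
\]
for a sequence of amplitudes $\e\to0$. They are $C^\infty$ in time, with values in $H^4$ for {\rm(A), (B)} and in $H^6$ for {\rm(C)}.
\end{theorem}

The second application has no external parameters.

\begin{theorem}[Finite gap solutions]\label{thm:gap}
Let $f$ be real analytic in $(u,u_x)\in\R^2$ with values in $C^4(\T)$. Consider $u_t=\pa_x\,\delta H_\epsilon/\delta u$ on the circle, with zero average and
\[
H_\epsilon:=\int_\T\Big(\frac12u_x^2+u^3+\epsilon f(x,u,u_x)\Big)dx .
\]
Fix a finite set of $\nu$ open gaps and a compact set $K\subset(0,\infty)^\nu$ of actions. For all actions in $K$, outside a set whose measure tends to zero with $\epsilon$, the corresponding finite gap torus of KdV persists as a linearly stable invariant torus, of class $C^\infty(\T^\nu,H^4)$, with diophantine frequency.
\end{theorem}

We now compare these results with the literature. The method of \cite{Airy,KdV,mKdV} was extended to Schr\"odinger equations by Feola-Procesi \cite{FP}, to generalized KdV equations by Giuliani \cite{Giu}, and to water waves, see \cite{BBHM}. These works use pseudo-differential or Fourier integral operators on the torus, and many derivatives in $x$. Corsi-Feola-Procesi \cite{CFP} gave an abstract iteration theorem for tame vector fields that applies to quasi-linear PDEs. There the solvability of the homological equations is a hypothesis, to be verified for each equation. In higher dimension $d$, You-Yuan \cite{YY} construct solutions of quasi-linear Schr\"odinger equations on $\T^d$ with at most $d$ frequencies. We know of no earlier result on quasi-periodic solutions of (B) or (C). For smooth densities, the persistence of finite gap tori is a theorem of Berti-Kappeler-Montalto \cite{BKM}, based on the special coordinates of \cite{KM}. What is new in Theorem \ref{thm:gap} is the low regularity in $x$, and the fact that it follows from an abstract theorem in the ordinary Birkhoff coordinates.

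Some comments are in order.
\begin{enumerate}
\item Condition (H3) is static: it involves no time dependence and no small divisors. Given the unperturbed gaps, it is automatic for perturbations of order at most $p-1$ (Lemma \ref{lem:crit} with $\alpha=0$). For the quasi-linear equations above it follows from one integration by parts.
\item The regularity required in $x$ does not depend on the number $\nu$ of frequencies. No compatibility conditions are imposed on $f$ at the boundary.
\item The theorem has limits. It requires analyticity in $u$, simple eigenvalues and $p\ge3$. In particular it does not cover second order Schr\"odinger equations, beams or water waves, nor the finitely differentiable densities of \cite{mKdV}.
\end{enumerate}

The proof of Theorem \ref{thm:main} has three ingredients.

\medskip\noindent\emph{Adiabatic normal form.}
Along a smooth motion, the $j$-th frozen eigenvector turns with speed $O(j)$. This is large, but much smaller than the gap $j^{p-1}$. Hence the high modes evolve adiabatically, and the linearized equation has approximate solutions with error $O(j^{-m})$ for every $m$ (section \ref{sec:ad}). Expansions of this kind are due to Howland \cite{How} and Nenciu \cite{Nen}. Duclos-\v S\v tov\'\i\v cek \cite{DS} combined them with a KAM scheme for linear Floquet operators with bounded perturbations.

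\medskip\noindent\emph{Approximate inverse.}
For functions analytic on a strip of width $\s$, the modes with $\lm_j\gg1/\s$ are not resonant and can be treated as an error. The other modes satisfy scalar equations with a large variable coefficient, as in Kuksin's lemma \cite{K}. We solve these by an integrating factor, on complex domains that are much thinner across the flow than along it (section \ref{sec:inv}). The resulting inverse reduces the error only by a factor $1/\log(1/\s)$. This is enough, and no tame estimates are needed.

\medskip\noindent\emph{The Nash-Moser iteration.}
We halve $\s$ at each step, as in the analytic smoothing of Moser \cite{Mo}. We correct the torus and the low Floquet modes simultaneously, as Luque-Villanueva \cite{LV} do in finite dimension (section \ref{sec:NM}). The unknown is the velocity rather than the position, as in the dual action of Clarke-Ekeland \cite{CE}. This makes the nonlinearity analytic on the energy space.

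\paragraph{Notation.}
The norm $\|\ \|$ is that of $E$ or of $\mL(E)$, and $[g]$ is the average of $g$ over $\T^\nu$. We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$. The constants never depend on the modes, on $\e$, or on the scales $\s_n$ introduced below. We decrease $\e_*$ whenever necessary.

\section{Functional setting}

In this section we study the frozen operator. We use the norms
\[
\|h\|_j:=\|h\|+|j|^p\|Jh\| ,
\]
and we write $E_j$ for $E$ with this norm.

\begin{lemma}\label{lem:scalar}
Assume {\rm(H1), (H2)}. For $\xx\in\mR$, the operator $T$ is skew-adjoint for a Hermitian product $(\,,)_\xx$ that is uniformly equivalent to that of $E$ and analytic in $\xx$, with bounded derivative.
\end{lemma}

\begin{proof}
The operator $T$ is $O(\e)$-close to $(S^0)^{-1}J$, so its eigenvalues with $|j|\le j_0$ remain simple and isolated. They remain imaginary because $T^*=-STS^{-1}$. Let $P_j$ be their spectral projectors and $Q_0:=1-\sum_{|j|\le j_0}P_j$. The operator $S$ is still coercive on the range of $Q_0$. We take $(h,k)_\xx:=\la SQ_0h,\overline{Q_0k}\ra+\sum_{|j|\le j_0}\la P_jh,\overline{P_jk}\ra$.
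\end{proof}

From now until section \ref{sec:app} we assume (H1)--(H4). Then $|\lm_j|\sim|j|^p$. Let $P_j$ be the rank one spectral projector of $A$ at $\ii\lm_j$, and let $R_j:=(A-\ii\lm_j)^{-1}(1-P_j)$ be the reduced resolvent. On $\mR$ the $P_j$ are orthogonal for $(\,,)_\xx$ and their sum is the identity.

\begin{lemma}\label{lem:proj}
The functions $\lm_j,P_j,R_j$ are holomorphic at distance less than $c/|j|$ from $\mR$, where
\begin{equation}\label{PR}
\begin{aligned}
\|P_j\|_{E\to E_j}&\lesssim1,&\qquad\|R_j\|_{E_j\to E_j}&\lesssim|j|^{1-p},\\
\|dP_j[\xx']\|_{E\to E_j}&\lesssim|j|\,\|dS[\xx']\|,& |d\lm_j[\xx']|&\lesssim|j|^p\|dS[\xx']\| .
\end{aligned}
\end{equation}
Moreover $\Om(P_jh,k)=\Om(h,P_{-j}k)$.
\end{lemma}

\begin{proof}
Fix a point of $\mR$. By (H3) there is a circle centred at $\ii\lm_j$, of radius $\sim|j|^{p-1}$, such that $0$ and the other eigenvalues lie outside it, at distance $\gtrsim|j|^{p-1}$. For $\zeta$ on this circle the spectral theorem gives $\|(1-\zeta T)^{-1}\|\lesssim|j|$ and $\|T(1-\zeta T)^{-1}\|\lesssim|j|^{1-p}$. That is,
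\[
\|(S-\zeta J)^{-1}\|_{E\to E_j}\lesssim|j| .
\]
By a Neumann series this bound persists when $S$ varies in a complex ball of $\mL(E)$ of radius $\sim1/|j|$. We have
\[
(A-\zeta)^{-1}=(S-\zeta J)^{-1}J=\zeta^{-1}\big((S-\zeta J)^{-1}S-1\big).
\]
Insert the last expression in $P_j=-\frac1{2\pi\ii}\oint(A-\zeta)^{-1}d\zeta$, and the middle one in $R_j=\frac1{2\pi\ii}\oint(A-\zeta)^{-1}(\zeta-\ii\lm_j)^{-1}d\zeta$. Since $\|J\|_{E_j\to E}\le|j|^{-p}$, this gives the first line of \eqref{PR} on a smaller ball. The eigenvalue stays inside the circle, so the second line follows from Cauchy estimates in $S$. The last assertion follows from $\Om(Th,k)=-\Om(h,Tk)$.
\end{proof}

We next choose eigenvectors. Their phases are more sensitive to $\xx$ than the projectors.

\begin{lemma}\label{lem:vec}
There are vectors $e_j=P_je_j$, smooth in $\e\in[-\e_*,\e_*]$ and holomorphic in $(\xi,u)$ at distance less than $cj^{-2}$ from $\Xi\times\mU$, with the following properties.

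$(i)$ $\|e_j\|\sim1$, and $e_{-j}=\bar e_j$ on $\mR$. The number $\Om(e_j,e_{-j})$ is a constant, of modulus $\sim|j|^{-p}$.

$(ii)$ The $1$-form $\theta_j$ defined by $P_j\,de_j=\theta_je_j$ satisfies $\theta_{-j}=-\theta_j$, and $\|\theta_j\|\lesssim j^2$ in the directions $(\xi,u)$.

$(iii)$ For $U:\T^\nu\to\mU$ bounded in $C^1$, the averages $[\theta_j(\pa_{\ph_i}U)]$ are $O(|\e|j^2)$. So are their derivatives along any path of bounded speed in $(\xi,U)$.
\end{lemma}

\begin{proof}
Let $\xi_*$ be the centre of $\Xi$. Start from unit eigenvectors at $(\xi,\e)=(\xi_*,0)$, with $e_{-j}=\bar e_j$. Transport them along $t\mapsto(\xi_*+t(\xi-\xi_*),t\e,u)$, $t\in[0,1]$, by Kato's equation $e'=(P'P-PP')e$, where $P=P_j$; see \cite{Kato}. Then $Pe=e$, $e'=P'e$ and $Pe'=0$. By Lemma \ref{lem:proj}, $\Om(e_j,e_{-j})$ is constant. At the starting point it equals $\la Se_j,\bar e_j\ra/(\ii\lm_j)$. This has modulus $\sim|j|^{-p}$, by coercivity for $|j|>j_0$ and by the non-degeneracy of $\Om$ for $|j|\le j_0$.

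Let $P^r$ and $(\,,)$ be the projector and the product along a real path at distance $O(j^{-2})$. Then
\[
(e',e)=(e',(P-P^r)e)+((P^r-P)e',e)=O(|j|\cdot|j|\cdot j^{-2})\|e\|^2 .
\]
Gronwall's lemma gives $\|e_j\|\sim1$. This proves $(i)$, and $(ii)$ follows by Cauchy estimates.

For $(iii)$ we let $\e$ vary as well. We have $d\theta_j={\rm tr}(P_j\,dP_j\wedge dP_j)$ and $\|\pa_{\ph_i}S\|\lesssim|\e|$. Along a path with parameter $t$, an integration by parts in $\ph_i$ and \eqref{PR} give
\[
\pa_t[\theta_j(\pa_{\ph_i}U)]=[d\theta_j(\pa_t,\pa_{\ph_i})]=O(|j|\cdot|\e||j|).
\]
At $\e=0$ the vector $e_j$ does not depend on $u$, so the average vanishes.
\end{proof}

\section{Adiabatic normal form}\label{sec:ad}

We write the linearized equation in the form $k=\pa_t(Tk)$, so that $h=Tk$ solves $J\dot h=Sh$. We look for approximate solutions $k_j\exp(\ii\int\mu_jdt)$, where $k_j$ and $\mu_j$ are functions of the jet $(u_0,\dots,u_d)=(u,\dot u,\dots,u^{(d)})$. On such functions the time derivative acts as $D:=\sum_iu_{i+1}\cdot\pa_{u_i}$. For $\varrho>0$ let
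\[
\mathcal J_j:=\big\{{\rm dist}((\xi,u_0),\Xi\times\mU)<cj^{-2},\ \ \|u_i\|_X<\varrho\ \text{ for }1\le i\le d\big\}.
\]

\begin{proposition}[Adiabatic normal form]\label{prop:ad}
For every $m$ there is $d$ such that, for every $\varrho$ and for $c,\e$ small, there are holomorphic functions $k_j^\ad$, $\mu_j^\ad$ on $\mathcal J_j$ with the following properties. Set
\[
\psi_j^\ad:=Tk_j^\ad,\qquad\rho_j^\ad:=k_j^\ad-(D+\ii\mu_j^\ad)\psi_j^\ad .
\]

$(i)$ $\|k_j^\ad\|\lesssim|j|^p$, $\ \|\psi_j^\ad-e_j\|\lesssim|j|^{-1}$ and $\|\rho_j^\ad\|\lesssim|j|^{-m}$.

$(ii)$ $\mu_j^\ad=\lm_j+\ii\theta_j(u_1)+\chi_j$, where $|\chi_j|\lesssim1$ and $\|d\chi_j\|\lesssim|j|$.

$(iii)$ $\mu_{-j}^\ad=-\mu_j^\ad$ and $\Om(\psi^\ad_j,\psi^\ad_{-j})=\Om(e_j,e_{-j})$. At real points $\mu_j^\ad$ is real and $k_{-j}^\ad=\overline{k_j^\ad}$.

$(iv)$ For each fixed $j$, the functions $\psi_j^\ad-e_j$, $\rho_j^\ad$ and $\chi_j$ are $O(\e)$.
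\end{proposition}

\begin{proof}
We drop the index $j$. Define operators $Z_r=(1-P)Z_rP$ and scalars $\beta_r$ by
\begin{equation}\label{ric}
Z_0:=0,\qquad\beta_r:=-{\rm tr}(P\,DZ_r),\qquad Z_{r+1}:=R\,(DP+DZ_r+\beta_rZ_r)\,P .
\end{equation}
They do not involve $e$. Thus they are holomorphic on the larger domain ${\rm dist}<c/|j|$, $\|u_i\|_X<2\varrho$, which we shrink slightly at each step. By Cauchy estimates, $D$ costs a factor $O(|j|)$, while $R$ gains $|j|^{1-p}\le j^{-2}$. By induction we get, in $\mL(E_j)$,
\[
\|Z_r\|\lesssim|j|^{-1},\qquad|\beta_r|\lesssim1,\qquad\|Z_{r+1}-Z_r\|\lesssim|j|^{-r-1},
\]
with constants depending on $r$. For $r\ge1$ set
\[
\psi:=(P+Z_r)e,\qquad k:=A\psi,\qquad\ii\mu:=\ii\lm-\theta(u_1)+\beta_r .
\]
Since $AR=\ii\lm R+1-P$, the vector $k$ is well defined and $\|k\|\lesssim|j|^p$. From $De=(DP)e+\theta(u_1)e$ and $P(DP)P=0$ we get $D\psi=(DP+DZ_r)e+\theta(u_1)\psi$. Therefore
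\[
\rho:=k-(D+\ii\mu)\psi=(A-\ii\lm)Z_re-(DP+DZ_r+\beta_rP+\beta_rZ_r)e .
\]
The definition of $\beta_r$ gives $P\rho=0$. Then, by \eqref{ric},
\[
\rho=-(1-P)\big(D(Z_r-Z_{r-1})+\beta_rZ_r-\beta_{r-1}Z_{r-1}\big)e=O(|j|^{1-r}).
\]
At $\e=0$ we have $DP=0$. Hence, for fixed $j$, the quantities $Z_r$, $\beta_r$, $\rho$ are $O(\e)$.

It remains to make $\mu$ real. Let $n:=\Om(\psi_j,\psi_{-j})/\Om(e_j,e_{-j})$. Since $|\Om(h,h')|\le|j|^{-p}\|h\|_j\|h'\|$, we have $n-1=O(1/|j|)$. Also $n-1=O(\e)$ for fixed $j$. So $|n-1|<1/2$ for all $j$ if $\e$ is small. The identity $Jk=S\psi$ and the symmetry of $S$ give $\Om(k_j,\psi_{-j})+\Om(\psi_j,k_{-j})=0$. Hence
\[
D\log n=-\ii(\mu_j+\mu_{-j})+O(|j|^{p+1-r}),
\]
where the remainder is linear in $\rho_{\pm j}$. We set $k_j^\ad:=n^{-1/2}k_j$ and $\mu_j^\ad:=\frac12(\mu_j-\mu_{-j})$. Then
\[
\rho_j^\ad=n^{-1/2}\Big(\rho_j+\tfrac12\big(\ii(\mu_j+\mu_{-j})+D\log n\big)\psi_j\Big)=O(|j|^{p+1-r}).
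\]
At real points $\bar\mu_j=-\mu_{-j}$, so $\mu_j^\ad$ is real. The function $\chi_j=-\frac\ii2(\beta_{r,j}-\beta_{r,-j})$ is bounded on the larger domain, so $\|d\chi_j\|\lesssim|j|$. We take $r\ge m+p+1$ and $d:=r+1$.
\end{proof}

\section{The nonlinear functional setting}\label{sec:setting}

We introduce auxiliary amplitudes $a\in\C^\nu$, close to $\mathbf 1=(1,\dots,1)$, and write $z:=(\xi,a)$. The initial approximation is
\[
\om_0:=\om^0(\xi),\qquad w_0:=\om_0\cdot\pa_\ph\sum_{i=1}^\nu a_i\big(e^{\ii\ph_i}\mathsf e_i+e^{-\ii\ph_i}\mathsf e_{-i}\big).
\]
For small $\e$, the implicit function theorem in $X$ solves $\nabla H(\xi,\e,u)=Jw$ by $u=G(w)$. The map $G$ takes values in $X$. It is bounded and holomorphic in $(\xi,w)$, for $w$ in a fixed complex $E$-neighbourhood of the values of $w_0$, and $d_wG=T$. We look for zeros of
\begin{equation}\label{F}
F(w,\om):=w-DU,\qquad U:=G(w),\qquad D:=\om\cdot\pa_\ph .
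\end{equation}
Since $JF=\nabla H(U)-JDU$, a zero of $F$ gives a solution $U(\om t)$ of \eqref{eq}. For \emph{every} $(w,\om)$ we have
\begin{equation}\label{noether}
[\Om(F,\pa_{\ph_i}U)]=0,\qquad i=1,\dots,\nu .
\end{equation}
Indeed $\la\nabla H(U),\pa_{\ph_i}U\ra=\pa_{\ph_i}H(U)$, while $[\Om(DU,\pa_{\ph_i}U)]$ changes sign after two integrations by parts.

We fix the constants
\begin{gather*}
s_1:=3\nu+3,\qquad\Lambda:=s_1+4,\qquad\tau:=\nu(\Lambda+1)+2,\qquad M:=11\tau,\\
m:=2p(M+1),\qquad s:=d+s_1,\qquad\kappa:=(2s+18)\tau ,
\end{gather*}
where $d=d(m)$ is given by Proposition \ref{prop:ad}. We choose $\varrho$ such that $\|D^iU\|_X<\varrho/2$, $1\le i\le d$, for all $(w,\om)$ that are $C^d$-close to $(w_0,\om_0)$. The functions $k_j^\ad,\mu_j^\ad,\psi_j^\ad,\rho_j^\ad$ will be evaluated on the jet $(U,DU,\dots,D^dU)$. The scales are
\[
\s_n:=2^{-n}\s_0,\quad\ell_n:=\log\frac1{\s_n},\quad K_n:=\s_n^{-\Lambda-1},\quad N_n:=\Big(\frac{\ell_n}{\s_n}\Big)^{1/p},\quad N_n^-:=\s_n^{-1/(2p)} .
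\]
We take first $\s_0$ small, and then $\e$ small depending on $\s_0$. Since $p\ge3$, the quantity $\s_nN_n^2$ is uniformly small.

At step $n$ we shall have a compact set $\mG_n\subset\Xi$ and functions $w_n(\ph,z)$, $\om_n(z)$. For $\xi_0\in\mG_n$ put $z_0:=(\xi_0,\mathbf 1)$ and $\om_*:=\om_n(z_0)\in\R^\nu$. For $0<t\le1$ let
\[
\mD_n^t:=\big\{(\ph+\ii r\om_*+\ii y,\,z):\ \ph\in\T^\nu,\ |r|<t\s_n,\ |y|<t\s_n^\Lambda,\ |z-z_0|<t\s_n^{2\tau}\big\},
\]
with $r,y$ real and $z$ complex. All estimates are uniform in $\xi_0$. All functions are defined by formulae that do not involve $\xi_0$, so they agree where two such domains overlap. When $t$ decreases by a fixed amount, a derivative in $(\ph,z)$ costs at most $O(\s_n^{-2\tau})$. The derivative $D$ costs only $O(\s_n^{-1})$, because $|\om_n(z)-\om_*|\lesssim\s_n^{2\tau}$.

The properties to be propagated are the following.
\begin{description}
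\item[$(\mathcal P1)_n$] The functions $w_n,\om_n$ are holomorphic on $\mD_n^1$ and real at real points. For $n\ge1$, the increments $w_n-w_{n-1}$, $\om_n-\om_{n-1}$ and their derivatives in $(\ph,z)$ up to order $s$ are bounded by $\s_{n-1}^{12\tau}$.
\item[$(\mathcal P2)_n$] $\delta_n:=\sup_{\xi_0}\sup_{\mD_n^1}\|F(w_n,\om_n)\|\le\s_n^\kappa$.
\item[$(\mathcal P3)_n$] For $j\in\bS^c$, $|j|\le N_n$, there are holomorphic functions
\[
k_j=k_j^\ad+\hat k_{j,n}(\ph,z),\qquad\mu_j=\mu_j^\ad+\hat\mu_{j,n}(z)
\]
on $\mD_n^1$, with $k_{-j}=\bar k_j$ and $\mu_{-j}=-\bar\mu_j$ at real points, such that
\[
\rho_j:=k_j-(D+\ii\mu_j)\psi_j,\qquad\psi_j:=Tk_j ,
\]
satisfies $\|\rho_j\|\le\s_n^M$. The corrections $\hat k_{j,n},\hat\mu_{j,n}$ vanish if $n=0$ or $|j|>N^-_{n-1}$. Their increments from step $n-1$, with the first derivatives, are bounded by $\s_{n-1}^{3\tau}$.
\end{description}
Summing the increments we get, also for the first derivatives,
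\begin{equation}\label{corr}
\|\hat k_{j,n}\|+|\hat\mu_{j,n}|\lesssim\min\{\s_0,|j|^{-2p}\}.
\end{equation}
On $\mD_n^1$ the point $(\xi,U)$ is $O(\s_n)$-close to $\Xi\times\mU$. So the jet lies well inside $\mathcal J_j$ for all $|j|\le N_n$.

Set $\mu_0:=0$. We define $\mG_{n+1}$ as the set of $\xi_0\in\mG_n$ such that, at $z=z_0$,
\begin{align}
|\om_n\cdot l|&\ge\s_n|l|^{-\nu}&&\forall\,0<|l|\le K_n,\label{dio}\\
|\om_n\cdot l+[\mu_j]-[\mu_k]|&\ge\s_n^\tau&&\forall\,|l|\le K_n,\ \ j\ne k\in\bS^c\cup\{0\},\ \ |j|,|k|\le N_n.\label{mel}
\end{align}

\section{Approximate inverse}\label{sec:inv}

In this section we assume $(\mathcal P1,2,3)_k$ for $k\le n$, we fix $\xi_0\in\mG_{n+1}$, and we drop the index $n$. We write $\|\ \|_t$ for the supremum over $\mD^t$, and $O(\s^\infty)$ for a quantity bounded by every power of $\s$. The goal is to invert approximately the operators
\[
L_jk:=k-(D+\ii\mu_j)(Tk),\qquad j\in\bS^c\cup\{0\},\ |j|\le N^- .
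\]
Note that $L_0=d_wF$. We begin with the scalar equations.

\begin{lemma}\label{lem:kuk}
Let $b=\mu_j-\mu_k$ with $j,k\in\bS^c\cup\{0\}$, $|j|,|k|\le N$. Let $\frac12\le t'<t\le1$ be fixed, and let $g$ be holomorphic on $\mD^t$, with $[g]=0$ if $j=k$. Then there is a holomorphic function $c$ such that
\[
\|c\|_{t'}\le\s^{-2\tau}\|g\|_t,\qquad\|(D+\ii b)c-g\|_{t'}=O(\s^\infty)\|g\|_t .
\]
If $j=k$, then $[c]=0$.
\end{lemma}

\begin{proof}
Let $\Pi_K$ be the Fourier truncation to $|l|\le K$. Each Fourier term of $g$ is bounded by $\|g\|_t$ on $\mD^t$. Since $K\s^\Lambda=1/\s$, we also have $\|g-\Pi_Kg\|_{t'}=O(\s^\infty)\|g\|_t$.

By Cauchy estimates on $\mathcal J_j$ and $(\mathcal P1)$, the derivatives of $\mu_j^\ad$ in $(\ph,z)$ up to order $s_1$ are $O(N^{p+2s_1})=O(\s^{-s_1-1})$. As $|z-z_0|<\s^{2\tau}$ and $\tau\ge\Lambda+3$, the inequalities \eqref{dio}, \eqref{mel} hold on all of $\mD^1$ with an extra factor $1/2$. If $j=k$ we take $c:=D^{-1}\Pi_Kg$.

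Let $j\ne k$, and define $\Phi:=D^{-1}\Pi_K(b-[b])$. The corrections $\hat\mu$ do not depend on $\ph$. Hence $\Phi$ is real for real $\ph$ and $z=z_0$, by Proposition \ref{prop:ad}-$(iii)$. Using \eqref{dio} and the decay of the Fourier coefficients of $b$, we obtain
\begin{equation}\label{dPhi}
|\pa_{(\ph,z)}\Phi|\lesssim\s^{-s_1-3}\sum_{l\ne0}|l|^{2\nu+1-s_1}\lesssim\s^{1-\Lambda}.
\end{equation}
Along the flow there is a much better bound. By \eqref{PR}, Lemma \ref{lem:vec} and Proposition \ref{prop:ad}-$(ii)$,
\[
|\mu_j-\lm_j^0(\xi_0)|\lesssim N^p(|\e|+\s^{2\tau})+N^2\lesssim\s^{-1}(1+|\e|\ell).
\]
The same bound therefore holds for $D\Phi=\Pi_K(b-[b])$ on a slightly smaller domain, and, by \eqref{dPhi}, for $\om_*\cdot\pa_\ph\Phi$.

Starting from a real point $(\ph,z_0)$, we reach any point of the domain by moving $z$, then $y$, then $r$. By \eqref{dPhi} the first two moves change $\Phi$ by $O(\s)$. The third changes it by $O(1+|\e|\ell)$. Thus $|e^{\pm\ii\Phi}|\lesssim\s^{-1/2}$ for small $\e$. We set
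\[
c:=e^{-\ii\Phi}(D+\ii[b])^{-1}\Pi_K(e^{\ii\Phi}g).
\]
By \eqref{mel}, $\|c\|_{t'}\lesssim\s^{-1}K^\nu\s^{-\tau}\|g\|_t=\s^{1-2\tau}\|g\|_t$. Finally,
\[
(D+\ii b)c-g=-e^{-\ii\Phi}(1-\Pi_K)(e^{\ii\Phi}g)+\ii c\,(1-\Pi_K)b=O(\s^\infty)\|g\|_t .\qedhere
\]
\end{proof}

The next lemma decomposes a vector along the approximate Floquet frame.

\begin{lemma}\label{lem:dec}
Every holomorphic function $f:\mD^1\to E$ can be written as
\begin{equation}\label{dec}
f=f'+\sum_{q\in\bS^c,\,|q|\le N}f_q\psi_q+x\cdot\pa_\ph U+y\cdot\pa_aU,
\end{equation}
where $f',f_q,x,y$ are holomorphic, linear in $f$, and satisfy pointwise
\[
\|f'\|+|f_q|+|x|+|y|\lesssim\|f\|,\qquad\|Tf'\|\lesssim\s\ell^{-1}\|f\| .
\]
\end{lemma}

\begin{proof}
For the tangential indices $q=\pm\bar\jmath_i$ we set
\[
\psi_q:=\tfrac12e^{\mp\ii\ph_i}\big(\pa_{a_i}U\mp\ii a_i^{-1}\pa_{\ph_i}U\big),
\]
and we replace $e_q$ by $P_q\mathsf e_{\pm i}$. Then $\psi_q-e_q=O(\s_0+|\e|)$. By Proposition \ref{prop:ad}-$(i),(iv)$ and \eqref{corr}, the sum $\sum_{0<|q|\le N}\|\psi_q-e_q\|^2$ tends to zero with $\s_0$ and $\e$, uniformly in $n$.

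Write $P_qf=\pi_q(f)e_q$ and $Q:=1-\sum_{0<|q|\le N}P_q$. A superscript $r$ denotes the value at a point of $\mR$ at distance $O(\s)$. By \eqref{PR}, $\|P_q-P_q^r\|\lesssim|q|\s$. The $P_q^r$ are orthogonal, so
\[
\sum_{0<|q|\le N}|\pi_q(f)|^2\lesssim(1+N^3\s^2)\|f\|^2\lesssim\|f\|^2,\qquad\|Q-Q^r\|\lesssim N^2\s\ll1 .
\]
Hence the operator $\mathcal W:=\sum_q(\psi_q-e_q)\pi_q$ has norm at most $1/2$. With $\tilde f:=(1+\mathcal W)^{-1}f$ we obtain $f=Q\tilde f+\sum_q\pi_q(\tilde f)\psi_q$. This is \eqref{dec}, with $f':=Q\tilde f$.

Finally let $g:=Tf'$. Then $Qg=g$. Also $T^r=(S^r)^{-1}S\,T$, so $T^rf'=g+O(\s)\|g\|$. Therefore
\[
g=Q^rT^rf'+O(N^2\s)\|g\| .
\]
Since $\|Q^rT^r\|\lesssim N^{-p}=\s/\ell$, the last estimate follows.
\end{proof}

\begin{theorem}[Approximate inverse]\label{thm:inv}
Let $j\in\bS^c\cup\{0\}$, $|j|\le N^-$, and let $f$ be holomorphic on $\mD^1$. Define, by means of \eqref{dec},
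\[
f^\flat:=[f_j]\psi_j\quad\text{if }j\ne0,\qquad f^\flat:=[x]\cdot\pa_\ph U+[y]\cdot\pa_aU\quad\text{if }j=0 .
\]
Then there is a holomorphic function $k$ such that
\[
\|k\|_{3/4}\le\s^{-5\tau}\|f\|_1,\qquad\|L_jk+f^\flat-f\|_{3/4}\lesssim\ell^{-1}\|f\|_1 .
\]
The construction commutes with complex conjugation, which changes $j$ into $-j$.
\end{theorem}

\begin{proof}
We have $\pa_\ph U=T\pa_\ph w$ and $\pa_aU=T\pa_aw$. From the definition of $\rho_q$ and by differentiating \eqref{F}, we get, for every scalar function $c$,
\begin{equation}\label{Lids}
\begin{aligned}
L_j(c\,k_q)&=c\,\rho_q-\big((D+\ii\mu_j-\ii\mu_q)c\big)\psi_q,\\
L_j(c\,\pa_{\ph_i}w)&=c\,\pa_{\ph_i}F-\big((D+\ii\mu_j)c\big)\pa_{\ph_i}U,\\
L_j(c\,\pa_{a_i}w)&=c\,\pa_{a_i}F-\big((D+\ii\mu_j)c\big)\pa_{a_i}U+c\,\pa_{a_i}\om\cdot\pa_\ph U .
\end{aligned}
\end{equation}
We take $k:=f'+\sum_qc_qk_q+\alpha\cdot\pa_\ph w+\beta\cdot\pa_aw$, where the coefficients solve, in the sense of Lemma \ref{lem:kuk},
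\[
(D+\ii\mu_j-\ii\mu_q)c_q=-f_q,\qquad(D+\ii\mu_j)\beta=-y,\qquad(D+\ii\mu_j)\alpha=-x+\sum_i\beta_i\,\pa_{a_i}\om .
\]
In the first equation with $q=j$, and in the last two with $j=0$, we first subtract the average from the right hand side. These averages make up $f^\flat$, since $[\beta]=0$ when $j=0$.

The coefficients are $O(\s^{-4\tau})\|f\|_1$ and $\sum_q\|k_q\|\lesssim N^{p+1}\le\s^{-2}$. This gives the bound on $k$. By $(\mathcal P2,3)$, the residuals $\rho_q$, $\pa_\ph F$, $\pa_aF$ are $O(\s^M)$. Hence
\[
L_jk+f^\flat-f=-(D+\ii\mu_j)(Tf')+O(\s^{M-5\tau})\|f\|_1 .
\]
Here $D$ costs $O(\s^{-1})$ and $|\mu_j|\lesssim\s^{-1/2}$. We conclude by Lemma \ref{lem:dec}.
\end{proof}

\section{The Nash-Moser nonlinear iteration}\label{sec:NM}

\begin{theorem}[Nash-Moser]\label{thm:NM}
Let $\gamma>0$ and $\mG_0:=\Xi$. For $\s_0$ small, and $\e$ small depending on $\s_0$, the properties $(\mathcal P1,2,3)_n$ hold for all $n\ge0$. The increments of $(w_n,\om_n)$ are $O(\s_n^{-5\tau}\delta_n)$ on $\mD_n^{3/4}$, and
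\begin{equation}\label{gain}
\delta_0\lesssim|\e|,\qquad\delta_{n+1}\lesssim\delta_n/\ell_n,\qquad\Big|\Xi\setminus\bigcap_n\mG_n\Big|<\gamma .
\end{equation}
\end{theorem}

\begin{proof}
{\sc Step 1:} \emph{The case $n=0$.}
For $\e=0$ we have $F(w_0,\om_0)=0$, so $\delta_0\lesssim|\e|$. There are finitely many modes with $|j|\le N_0$, and for them $\rho_j^\ad=O(\e)$. So $(\mathcal P1,2,3)_0$ hold for small $\e$.

\smallskip
{\sc Step 2:} \emph{The inductive step.}
Let $\xi_0\in\mG_{n+1}$ and drop the index $n$. Apply Theorem \ref{thm:inv} with $j=0$ and $f=F(w,\om)$, and set
\[
w_{n+1}:=w-k,\qquad\om_{n+1}:=\om+[x].
\]
On $\mD^{1/2}$ the derivatives of the increments up to order $s$ are $O(\s^{\kappa-5\tau-2\tau s})=O(\s^{13\tau})$. In particular $\mD_{n+1}^1\subset\mD_n^{1/2}$, and $(\mathcal P1)_{n+1}$ holds. By Taylor's formula,
\[
F_{n+1}:=F(w_{n+1},\om_{n+1})=F-L_0k-[x]\cdot\pa_\ph U+O(\s^{-11\tau}\delta^2)=[y]\cdot\pa_aU+O(\delta/\ell).
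\]
We insert this in the identity \eqref{noether} for $(w_{n+1},\om_{n+1})$. The matrix $[\Om(\pa_{a_i}U,\pa_{\ph_{i'}}U_{n+1})]$ is $O(\s_0+|\e|)$-close to the invertible diagonal matrix with entries $-2\ii\,\Om(\mathsf e_i,\mathsf e_{-i})$. Hence $|[y]|\lesssim\delta/\ell$, and $\delta_{n+1}\lesssim\delta/\ell$. The constant does not depend on $\s_0$. So for small $\s_0$ we have $\delta_{n+1}\le2^{-\kappa}\delta$, which gives $(\mathcal P2)_{n+1}$.

Now let $j\in\bS^c$, $|j|\le N^-$. Apply Theorem \ref{thm:inv} with $f=\rho_j=L_jk_j$, and set
\[
\hat k_{j,n+1}:=\hat k_{j,n}-k,\qquad\hat\mu_{j,n+1}:=\hat\mu_{j,n}-\ii[f_j].
\]
These increments are $O(\s^{6\tau})$ and their first derivatives are $O(\s^{4\tau})$. If $(w,\om)$ is kept fixed, the new residual is
\[
\rho_j-L_jk-[f_j]\psi_j+[f_j]\,Tk=O(\s^M/\ell).
\]
It remains to replace $(w,\om)$ by $(w_{n+1},\om_{n+1})$. For any corrections $\hat k_j,\hat\mu_j$ the residual equals
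\[
\rho_j^\ad+\hat k_j-(D+\ii\mu_j^\ad+\ii\hat\mu_j)(T\hat k_j)-\ii\hat\mu_j\psi_j^\ad .
\]
By Cauchy estimates on $\mathcal J_j$ and \eqref{corr}, this is a Lipschitz function of $(w,\om)$ in the $C^s$ norm, with constant $O(|j|^{p+2})=O(\s^{-1})$. So the replacement costs $O(\s^{12\tau-1})$, and the residual is at most $\s_{n+1}^M$.

For $N_n^-<|j|\le N_{n+1}$ there are no corrections, and $\|\rho_j^\ad\|\lesssim|j|^{-m}\le\s^{M+1}$. This proves $(\mathcal P3)_{n+1}$.

\smallskip
{\sc Step 3:} \emph{The measure estimate.}
We put $a=\mathbf 1$. The increments made at step $k$ are Lipschitz on $\mG_{k+1}$ with constant $O(\s_k)$. Indeed, for two points at distance less than $\s_{k+1}^{2\tau}$ we use the bound on the derivative, and otherwise the bound on the size. Hence $\om_n-\om_0$, $\hat\mu_{j,n}$ and $w_n-w_0\in C^d(\T^\nu,E)$ are Lipschitz on $\mG_n$ with constant $O(\s_0)$. By (H4) and Fubini's theorem, \eqref{dio} removes a set of measure $O(\s_n)$.

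To treat \eqref{mel}, set
\[
\phi_{jk}:={\rm Re}\,([\mu_j]-[\mu_k]),\qquad\Delta_{jk}:=\big|\,j|j|^{p-1}-k|k|^{p-1}\big|\gtrsim(|j|+|k|)^{p-1}\ge j^2+k^2 .
\]
The average $[\mu_j]$ is the sum of four terms:
\[
[\mu_j]=[\lm_j]+\ii\sum_i\om_i\,[\theta_j(\pa_{\ph_i}U)]+[\chi_j]+\hat\mu_j .
\]
By (H3) and Lemma \ref{lem:vec}-$(iii)$, $|\phi_{jk}|\ge c\Delta_{jk}-C$. Thus \eqref{mel} can fail only if $\Delta_{jk}\lesssim1+|l|$.

Given $\xi,\xi'\in\mG_n$, we interpolate linearly $\xi$, $\om_n-\om_0$ and $w_n-w_0$. This gives a path of speed $O(|\xi-\xi'|)$ along which $U$ stays in $\mU$. We estimate the four terms along it by (H3), Lemma \ref{lem:vec}-$(iii)$, Proposition \ref{prop:ad}-$(ii)$ and the previous paragraph. Since $\eta_j\to0$, for every $\eta>0$ we get
\[
{\rm Lip}\,\phi_{jk}\le C(|\e|+\eta)\Delta_{jk}+C_\eta .
\]
Take $\om^0$ as the variable in place of $\xi$. If $\eta$ and $\e$ are small, there is $l_*$, independent of $\s_0$ and $n$, with the following property. For $|l|>l_*$ and $\Delta_{jk}\lesssim|l|$, the function $\om_n\cdot l+\phi_{jk}$ differs from $\om^0\cdot l$ by a function with Lipschitz constant at most $|l|/2$. By Fubini's theorem, each such triple $(l,j,k)$ removes a set of measure $O(\s_n^\tau)$. At step $n$ they remove altogether $O(\s_n^\tau K_n^\nu N_n^2)=O(\s_n)$. The sum over $n$ is $O(\s_0)$.

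There remain the finitely many triples with $|l|\le l_*$ and $\Delta_{jk}\lesssim1+l_*$. For these, the divisor differs from $\om^0\cdot l+\lm_j^0-\lm_k^0$ by $O(\s_0+|\e|)$, uniformly in $n$. By (H4) and analyticity, the measure that they remove in all the steps together tends to zero with $\s_0$ and $\e$. This proves \eqref{gain}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:main} concluded.}
Let $\xi\in\Xi_\e:=\bigcap_n\mG_n$ and $a=\mathbf 1$. Since $\ell_n\to\infty$, \eqref{gain} shows that $\delta_n=O(\s_n^k)$ for every $k$. By Cauchy estimates, $w_n$ converges in $C^\infty(\T^\nu,E)$ to some $w$, and $\om_n\to\om$, with $F(w,\om)=0$. The bound on $U=G(w)$ and $\om$ follows from $\delta_n\lesssim2^{-\kappa n}|\e|$. Given $l\ne0$, apply \eqref{dio} at the first $n$ with $|l|\le K_n$. Then $\s_n\ge\s_0/|l|$, and $(\mathcal P1)$ gives $|\om\cdot l|\ge\frac12\s_0|l|^{-\nu-1}$.

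We now prove the stability. For each $j\in\bS^c$ the functions $k_j,\mu_j$ converge in $C^1$, and $\rho_j=0$ in the limit. Thus
\[
h_j(t):=\exp\Big(\ii\int_0^t\mu_j(\om t')\,dt'\Big)\psi_j(\om t)
\]
solves the linearized equation. The number $\Om(h_j,\bar h_j)$ is conserved. It is not zero, by Proposition \ref{prop:ad}-$(iii)$ and \eqref{corr}. If the constant $\hat\mu_j$ were not real, $h_j$ would tend to zero in one time direction. So $\mu_j$ is real and the exponential has modulus one.

Let $Y_i:=\lim\pa_{a_i}U_n$ and $v_i:=\lim\pa_{a_i}\om_n$. By \eqref{Lids}, the functions $\pa_{\ph_i}U(\om t)$ and $Y_i(\om t)+t\,v_i\cdot\pa_\ph U(\om t)$ are solutions too. At real points the argument of Lemma \ref{lem:dec} applies with $N=\infty$ and $Q=0$. It shows that the vectors $\psi_j$, $\pa_{\ph_i}U$, $Y_i$ form a Riesz basis of the complexification of $E$, uniformly in $\ph$. Expanding $h(0)$ in this basis we obtain a solution that satisfies \eqref{stab}. It is the only one, because $\Om$ is non-degenerate and the symplectic product of $h$ with each of the above solutions is conserved. \qed

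\section{Applications}\label{sec:app}

\subsection{A criterion for the gap condition}

For a direction $\xx'=(\xi',\e',u')$ we write $|\xx'|_\e:=|\e'|+|\e||\xx'|$.

\begin{lemma}\label{lem:crit}
Assume {\rm(H1), (H2)}, and $g_j\sim j^{p-1}$ at $\e=0$, where $p\ge3$. Suppose that for all $\xx\in\mR$ and all real $\xx'$ there is $\alpha=O(|\xx'|_\e)$ such that every unit eigenvector $e$, with $Se=\ii\lm Je$ and $\lm>0$, satisfies
\begin{equation}\label{crit}
|\la(dS[\xx']-\alpha S)e,\bar e\ra|\lesssim\lm^{-1/p}|\xx'|_\e+\lm^{-2/p}|\xx'| .
\end{equation}
Then {\rm(H3)} holds for small $\e_*$.
\end{lemma}

\begin{proof}
The eigenvalues with $j\le j_0$ are isolated and have bounded derivatives. By Lemma \ref{lem:scalar} and Rellich's theorem \cite{Kato}, the others are piecewise analytic along segments, with
\begin{equation}\label{HF}
\lm'/\lm=\la S'e,\bar e\ra/\la Se,\bar e\ra
\end{equation}
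for a suitable eigenvector $e$. Hence $\lm_j\sim j^p$ on $\mR$, and \eqref{crit} gives
\[
g_j'=\alpha g_j+O\big(j^{p-1}|\xx'|_\e+j^{p-2}|\xx'|\big).
\]
Integrating in $\e$ we find $g_j=g_j|_{\e=0}+O(|\e|j^{p-1})$. The directions with $\e'=0$ then give the second part of (H3), with $\eta_j=C/j$.
\end{proof}

For problems (A) and (B), let $E$ be the space of $H^1$ functions with zero average that satisfy the boundary conditions, with $\la h,k\ra=\int h_xk_x$. Let $X=H^4\cap E$ and $\Om(h,k)=\int(\pa_x^{-1}h)k$. Then $\|Jh\|\sim\|h\|_{H^{-2}}$. The Hessians have the form
\[
\fs(h,k)=\int(a\,h_xk_x+b\,hk)\,dx ,
\]
where $a\ge1/2$ is bounded in $C^2$ and $b$ is bounded in $C^0$. The next lemma says that the energy of an eigenfunction has a limiting distribution.

\begin{lemma}\label{lem:rel}
Let $\lm\gtrsim1$ and $h\in X$, with $\|h\|\lesssim1$, $\|h\|_X\lesssim\lm$ and
\begin{equation}\label{quasi}
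|\fs(h,k)-\ii\lm\Om(h,k)|\lesssim\lm^{-1}\|k\|\qquad\forall k\in E .
\end{equation}
Then $\|h\|_{L^2}\lesssim\lm^{-1/3}$ and, for every real $c\in C^2$,
\[
\Big|\int c\,|h_x|^2-\alpha\,\fs(h,\bar h)\Big|\lesssim\lm^{-1/3}\|c\|_{C^2},\qquad\alpha:=\frac{\int c\,a^{-4/3}}{\int a^{-1/3}} .
\]
\end{lemma}

\begin{proof}
By \eqref{quasi}, $\|Jh\|\lesssim\lm^{-1}$. Interpolation gives $\|h\|_{L^2}\lesssim\lm^{-1/3}$ and $\|h\|_{H^2}\lesssim\lm^{1/3}$. Let
\[
\beta(x):=\tfrac23\,a^{1/3}(x)\int_0^xa^{-4/3}(c-\alpha a).
\]
Then $\beta(0)=\beta(2\pi)=0$ and $\frac32a\beta_x-\frac12a_x\beta=c-\alpha a$. The function $k:=(\beta\bar h)_x$ belongs to $E$, and $\Om(h,k)=-\int\beta|h|^2$ is real. So \eqref{quasi} gives ${\rm Re}\,\fs(h,k)=O(\lm^{-2/3})\|c\|_{C^2}$. On the other hand, integrating by parts,
\[
{\rm Re}\,\fs(h,k)=\int\big(\tfrac32a\beta_x-\tfrac12a_x\beta\big)|h_x|^2+O(\|h\|\,\|h\|_{L^2})\|c\|_{C^2}.\qedhere
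\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:bvp}}

We apply Theorem \ref{thm:main} to the rescaled Hamiltonian $\e^{-2}H(\e u)$, with $\mU$ a large ball. For (A), (B) we have $p=3$. For (C) we take $p=4$, $E=H^2_0((0,1),\R^2)$, $X=H^6\cap E$ and $\Om(h,k)=\int(\ii h)\cdot k$; again $\|Jh\|\sim\|h\|_{H^{-2}}$. In all cases (H1) follows from the algebra property of Sobolev spaces and elliptic regularity. For small $V$ the operator $S^0$ is coercive.

\medskip\noindent\emph{The unperturbed spectrum.}
Let first $V=0$. In (A), $\lm_j^0=j^3$. In (C) we have the classical simple spectrum of the clamped rod, $\lm_j^0=\varkappa_j^4$ with $\cos\varkappa_j\cosh\varkappa_j=1$ and $\varkappa_j=(j+\frac12)\pi+o(1)$.

In (B), we regard an eigenfunction as a periodic function. Its Fourier coefficients satisfy $\sum h_n=0$ and $(n^2-\lm/n)h_n=C_0$, where the Lagrange multiplier $C_0$ cannot vanish. So the eigenvalues are simple, and they are the roots of
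\[
\sum_{n\ne0}\frac n{n^3-\lm}=\sum_{n\ge1}\frac{2n^4}{n^6-\lm^2}=0 .
\]
There is no root in $(0,1)$ and exactly one in each interval $(j^3,(j+1)^3)$. With $\lm=\varkappa^3$, partial fractions turn the equation into $\sum_{\zeta^3=1}\zeta^{-1}\cot(\pi\zeta\varkappa)=0$. Thus $\cot\pi\varkappa_j\to\sqrt3$ and $\varkappa_j=j+\frac16+o(1)$.

In all cases $g_j\sim j^{p-1}$. By \eqref{HF}, a small potential moves $\lm_j^0$ by $O(\|V\|_{C^0}j^{p-2})$. So (H2) and the bounds $g_j\sim j^{p-1}$ at $\e=0$ hold for $V$ in a small ball.

\medskip\noindent\emph{The gap condition.}
In (A) and (B), a unit eigenvector $h$ satisfies the hypotheses of Lemma \ref{lem:rel}, because $h=\ii\lm S^{-1}Jh$. The derivatives of the coefficients in a direction $\xx'$ satisfy $\|a'\|_{C^2}\lesssim|\xx'|_\e$ and $\|b'\|_{C^0}\lesssim|\xx'|$. Lemma \ref{lem:rel} with $c=a'$ gives \eqref{crit}.

In (C), the Hessian $\fs(h,k)$ is $\int a\,h_{xx}\cdot k_{xx}$ plus terms in which at most one factor has two derivatives. Here $a$ is a symmetric $2\times2$ matrix close to the identity, and all coefficients are bounded in $C^3$. Apart from $V$, their derivatives in the direction $\xx'$ are $O(|\xx'|_\e)$ in $C^3$. A unit eigenvector satisfies $\|h\|_{H^1}\lesssim\lm^{-1/4}$ and $\|h\|_{L^2}\lesssim\lm^{-1/2}$.

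Put $c:=a'$. There is a unique number $\alpha$ for which the problem
\[
8\beta_x-\beta\,(\log\det a)_x={\rm tr}(a^{-1}c)-2\alpha,\qquad\beta(0)=\beta(1)=0,
\]
has a solution. Then the matrix $\mathfrak m:=\frac12a^{-1}(c-\alpha a-4\beta_xa+\beta a_x)$ is traceless. Let $\Gamma:=\beta\pa_x+\frac12\beta_x+\mathfrak m$. We have $\Gamma h\in E$, and $\Gamma$ is real and skew for $\Om$. So $\Om(h,\Gamma\bar h)$ is real, and ${\rm Re}\,\fs(h,\Gamma\bar h)=0$ by the eigenvalue equation. Since the principal part of $\Gamma$ is scalar, an integration by parts removes the third derivatives from this identity. It leaves
\[
0=\int\big(4\beta_xa-\beta a_x+a\mathfrak m+\mathfrak m^Ta\big)h_{xx}\cdot\bar h_{xx}+O(\|h\|\,\|h\|_{H^1})\|c\|_{C^3}.
\]
The matrix in brackets equals $c-\alpha a$, and \eqref{crit} follows.

\medskip\noindent\emph{Non-degeneracy.}
We claim that any finite set of the analytic functions $V\mapsto\lm_j^0(V)$, $j\ge1$, has independent differentials at some $V$. By \eqref{HF}, $d\lm_j^0[W]$ is a nonzero multiple of $\int W|h_j|^2$, where $h_j$ is the eigenfunction.

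In (B) and (C) we take $V=0$ and continue the functions $|h_j|^2$ analytically to $x\in\R$. In (B), the Fourier series above shows that $h_j$ is a combination of the three exponentials $e^{\ii\zeta\varkappa_jx}$, with nonzero coefficients. So $|h_j|^2\sim e^{\sqrt3\varkappa_jx}$ as $x\to+\infty$. In (C), $h_j$ is even or odd about $x=1/2$ and is not purely trigonometric, so $|h_j|^2\sim e^{2\varkappa_jx}$. The growth rates are distinct, so these functions are independent.

In (A) we take trigonometric polynomials $V=2\sum_{n\ge1}v_n\cos nx$. Second order perturbation theory gives
\[
\lm_j^0=j^3+\sum_nc_j(n)v_n^2+O(|v|^3),\qquad c_j(n)=\sum_\pm\frac{j(j\pm n)}{j^3-(j\pm n)^3}=\frac{-2jn^2}{n^4-3j^2n^2+9j^4}.
\]
The rational functions $c_j$ have their poles on the distinct circles $|n|=\sqrt3\,j$. Hence they are independent on the positive integers. So a suitable minor of $(\pa\lm^0_j/\pa v_n)$ does not vanish identically, and the claim is proved.

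By analyticity, each finite set of differentials is independent on an open dense set of potentials. On the intersection of these sets, each divisor in (H4) has nonzero differential, so its zero set is nowhere dense. Hence there is a residual set $\mathcal V$ on which all finite sets of differentials are independent and no divisor vanishes. For $V_0\in\mathcal V$ we choose the $W_i$ dual to the differentials $d\lm^0_{\bar\jmath_i}(V_0)$. Then (H4) holds on a small ball $\Xi$.

Finally we apply Theorem \ref{thm:main} with $\gamma=2^{-k}$ and an amplitude $\e_k$ so small that $\e_k+C\e_k\le1/k$. By the Borel-Cantelli lemma, almost every $\xi$ belongs to $\Xi_{\e_k}$ for all large $k$. \qed

\subsection{Proof of Theorem \ref{thm:gap}}

We use the spaces $E,X$ of problem (A); here $J$ maps $E$ onto $X$. We need the following facts from \cite{KP} (Theorems 1.1 and 15.4 and Proposition 15.5; see also \cite{BKM}), rescaled to period $2\pi$. We identify the Birkhoff coordinates $q=(q_n)_{n\ge1}$, $q_n\in\R^2$, with functions by means of the weighted Fourier transform.
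\begin{enumerate}
\item There is a real analytic symplectic diffeomorphism $\Psi$ of $E$, which restricts to an analytic diffeomorphism of $X$, such that $H_0\circ\Psi$ is an analytic function $\mathcal H$ of the actions $I_n=|q_n|^2/2$.
\item The frequencies $\varpi_n:=\pa\mathcal H/\pa I_n$ satisfy $\varpi_n=n^3+O(n)$, locally uniformly.
\item Let $\mathbb A$ be the set of open gaps. Consider the frequencies as functions of $\xi=(I_n)_{n\in\mathbb A}$, the other actions being zero. Then $\det(\pa\varpi_n/\pa\xi_{n'})_{n,n'\in\mathbb A}$ does not vanish identically. Neither does any combination $\sum l_n\varpi_n$ with integer coefficients and $1\le\sum_{n\notin\mathbb A}|l_n|\le2$.
\end{enumerate}
Hence almost every $\xi$ is the centre of a ball $\Xi$ on which the tangential frequency map is a diffeomorphism and the $|\varpi_n|$ are distinct and nonzero. Finitely many such balls cover $K$ up to a set of arbitrarily small measure, so it suffices to treat one of them.

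Write $\epsilon=\e^3$ and define $q=\Theta(\xi,\e,u)$ by
\[
q_n:=u_n\sqrt{\frac{\xi_n+\e^2(I_n(u)-1)}{I_n(u)}}\quad(n\in\mathbb A),\qquad q_n:=\e u_n\quad(n\notin\mathbb A).
\]
This map multiplies $\Om$ by $\e^2$. The transformed Hamiltonian is
\[
H(\xi,\e,u):=\e^{-2}\big(H_{\e^3}(\Psi(\Theta))-\mathcal H(\xi,0)\big).
\]
We consider it on a small neighbourhood $\mU$ of the torus $\{I_n=1\text{ for }n\in\mathbb A,\ u_n=0\text{ for }n\notin\mathbb A\}$. It is analytic at $\e=0$, because $\mathcal H(\Theta)$ is even in $\e$. There it equals $\sum_n\varpi_n(\xi)I_n$ up to a constant. After ordering the modes by $|\varpi_n|$, we obtain (H2), (H4) and $g_j\sim j^2$ at $\e=0$.

Let $\mathcal X:X\to E$ be the vector field of $H_{\e^3}$, and let $\mathcal Y(q):=d\Psi(q)^{-1}\mathcal X(\Psi(q))$. The normal component of the vector field of $H$ is that of $\e^{-1}\mathcal Y(\Theta)$. It is analytic with values in $E$, because the normal component of $\mathcal Y(\Theta)$ vanishes at $\e=0$. The tangential components are partial derivatives of $H$. Thus $\nabla H$ is analytic with values in $X$.

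Let $\fs$ be the Hessian of $H_{\e^3}$ at $\Psi(\Theta)$, and let $\mL:=d\Psi(\Theta)$. This map is symplectic and bounded on $E$ and on $X$. We claim that
\begin{equation}\label{struct}
\la Sh,k\ra=\fs(\mL h,\mL k)+\Om(Bh,k),
\end{equation}
where $B(\xx)$ is bounded and holomorphic with values in $\mL(E)$. Equivalently, the difference of the two Hessians is holomorphic as a form bounded by $C\|h\|\,\|Jk\|$. There are three cases.

If $h$ and $k$ are normal, then $\la Sh,k\ra=\Om(d\mathcal Y(\Theta)h,k)$. The derivative of the factor $\mathcal X\circ\Psi$ gives $\fs(\mL h,\mL k)$. The derivative of the factor $d\Psi^{-1}$, applied to the vector $\mathcal X\in E$, gives a bounded operator on $E$. If $h$ is tangential, then $h$ and $\mL h$ belong to $X$. So both Hessians are of the form $\Om(h',k)$ with $\|h'\|\lesssim\|h\|$. If $k$ is tangential, by symmetry both are $O(\|h\|\,\|k\|)$, and $\|k\|\sim\|Jk\|$. This proves \eqref{struct}, and with it (H1).

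Let $e$ be a unit eigenvector, so that $\|Je\|\lesssim\lm^{-1}$ and $\|e\|_X\lesssim\lm$. By \eqref{struct} and the symmetry of its last term, $h:=\mL e$ satisfies the hypotheses of Lemma \ref{lem:rel}. Differentiating \eqref{struct} in a direction $\xx'$, we get
\[
\la dS[\xx']e,\bar e\ra=\int\big(a'|h_x|^2+b'|h|^2\big)+2\,{\rm Re}\,\fs(h,\Gamma\bar h)+\Om(B'e,\bar e),\qquad\Gamma:=\mL'\mL^{-1}.
\]
The operator $\Gamma$ is real, bounded on $E$ and skew for $\Om$. So $\Om(h,\Gamma\bar h)$ is real, and by \eqref{quasi} the last two terms are $O(\lm^{-1}|\xx'|)$. Since $a=1+\e^3\pa^2_{u_x}f$, we have $\|a'\|_{C^2}\lesssim|\xx'|_\e$, while $\|b'\|_{C^0}\lesssim|\xx'|$. Lemma \ref{lem:rel} now gives \eqref{crit}, and Lemma \ref{lem:crit} gives (H3).

Theorem \ref{thm:main} applies. The map $\Psi\circ\Theta$ carries the tori that it provides to invariant tori of $H_\epsilon$, which converge to the finite gap tori as $\epsilon\to0$. \qed

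\end{document}
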